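\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\title{Inverse Scattering Problems for Short-Range Surfaces:\\ Uniqueness and a Support Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a non-compact Riemannian surface from its scattering matrix when the metric is unknown everywhere, including near infinity. We prove that the scattering matrix at all energies determines a surface with one asymptotically Euclidean end, of arbitrary topology, under the sole assumption that the metric is of short range. The main tool is a unique continuation theorem from infinity, obtained by regarding time as the orbit space $\R^m/O(m)$ and letting $m\to\infty$. This tool also yields Helgason's support theorem for the radiation fields of every asymptotically conic manifold, in any dimension.
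\end{abstract}

\section{Introduction}

\subsection{Inverse scattering when the end is unknown}

Let $(X,g)$ be a complete, connected, smooth Riemannian surface without boundary, and let $\Delta$ be its nonnegative Laplacian. For $a\in\R$, denote by $\Sigma^a$ the smooth functions $u$, defined for large $z\in\C=\R^2$, such that $|\p^\alpha u|\le C_\alpha|z|^{a-|\alpha|}$ for all $\alpha$. We call $X$ a \emph{short-range surface} if a chart $z$ identifies the complement of a compact set with the exterior of a disc, and
\begin{equation}\label{sr}
g_{ik}-\delta_{ik}\in\Sigma^{-\mu}\quad\text{for some }\mu>1 .
\end{equation}
Decreasing $\mu$, we always take $1<\mu<2$. Write $u\in B^*$ if $R^{-1}\int_{|z|<R}|u|^2$ stays bounded as $R\to\infty$, and $u\simeq0$ if it tends to zero. For $\la>0$ and $a_-\in L^2(\mathbb S^1)$, there is a unique $e\in B^*$ such that, for some $a_+\in L^2(\mathbb S^1)$,
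\begin{equation}\label{far}
(\Delta-\la^2)e=0,\qquad e\simeq |z|^{-1/2}\big(e^{-i\la|z|}a_-(\theta)+e^{i\la|z|}a_+(\theta)\big),\quad \theta=\arg z .
\end{equation}
The scattering matrix is the map $S(\la):a_-\mapsto a_+$. It is unaffected by a change of chart $z\mapsto z+\psi(z)$ with $\psi\in\Sigma^{1-\mu}$. Such changes, and the resulting charts, are called \emph{admissible}.

\begin{problem}\label{P1}{\rm
Let two short-range surfaces have the same scattering matrix for all $\la>0$. Must they be isometric?}
\end{problem}

The problem contains the recovery of a sound speed $c$ in the plane, since $c^2$ times the Euclidean Laplacian is the Laplacian of $c^{-2}|dz|^2$.

If the metric is Euclidean outside a compact set, the answer is affirmative by the boundary control method of Belishev and Kurylev \cite{Bel,BK} and Tataru's unique continuation theorem \cite{Tat}. A recent semiclassical result for compactly supported perturbations is given in \cite{Nic}. Isozaki and Lassas \cite{IL} treat very general ends, but assume that the two manifolds have isometric observed ends. S\'a Barreto \cite{SB05} needs no such assumption on asymptotically hyperbolic manifolds. For Euclidean ends of dimension at least three, Joshi and S\'a Barreto \cite{JS} recover the asymptotic expansion of a metric which has one. This leaves a rapidly decreasing error undetermined.

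In the plane, even the asymptotic expansion is out of reach of that method. The singularities of $S(\la)$ give the integrals of the leading unknown term over lines far from the origin. These integrals all vanish for the conformal perturbation $|z|^{-2}\cos4\theta$, which does change the curvature. There are also rapidly decreasing potentials in the plane that are transparent at a given energy \cite{GN}; see \cite{GST} for uniqueness under much faster decay. As far as we know, Problem \ref{P1} has been open even for sound speeds with $c-1$ in the Schwartz class.

To start the boundary control method at infinity, one needs a support theorem. Let $X$ now be a complete connected manifold of dimension $n\ge2$. A \emph{conic end} of $X$ is an open subset $(r_*,\infty)\times Y$, with $r_*>0$ and $(Y,h_0)$ closed and connected, on which
\begin{equation}\label{conic}
g=dr^2+r^2h(r),\qquad |\p_r^j\nabla_Y^k(h(r)-h_0)|\le C_{jk}\,r^{-1-j}\quad\text{for all }j,k .
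\end{equation}
Every scattering metric in the sense of Melrose \cite{Mel} has this form, see \cite[Section 2.1]{GLT}. The notation $O(r^{-\infty})$ means that a function and all its derivatives decay faster than every power of $r$. Friedlander's radiation fields \cite{Fr} of a solution of $(\p_t^2+\Delta)u=0$ are
\[
\mathcal R_\pm u(s,y)=\lim_{r\to\infty}r^{(n-1)/2}(\p_tu)(\pm(r+s),r,y).
\]
If the Cauchy data vanish for $r>R$, then $\mathcal R_\pm u=0$ for $s<-R$.

\begin{problem}\label{P2}{\rm
Does the converse hold for Cauchy data that are $O(r^{-\infty})$?}
\end{problem}

In $\R^n$ this is Helgason's support theorem for the Radon transform, and no fixed polynomial rate of decay suffices \cite{Hel}. S\'a Barreto \cite{SB08} proved it for metrics that are warped products near infinity, with the inverse scattering problem as his motivation. A local version is studied in \cite{SB13}. Alexakis, Schlue and Shao \cite{ASS} proved unique continuation from infinity for time-dependent operators. On perturbations of Minkowski space they need vanishing on more than half of null infinity, and smaller sets suffice when the mass is positive. Problem \ref{P2} concerns an arbitrarily small neighborhood of spatial infinity, with no mass.

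Our approach has a parallel in the work of Kurylev, Lassas, Lu and Yamaguchi \cite{KLLY} on Gel'fand's problem for collapsing manifolds (see \cite{HL} for a recent extension). They view a weighted Laplacian on an orbit space as the $O(n)$-invariant part of an operator on a manifold upstairs. They prove unique continuation upstairs, pass to the quotient by averaging, and then run the boundary control method. We use a similar averaging in the time variable. A wave on $\R\times X$ is lifted to $\R^m\times X$ and averaged over $O(m)$. An estimate independent of $m$ then gives unique continuation as $m\to\infty$. We also use a degenerate limit of the space itself. At low energy the compact part of $X$ shrinks to a point on the scale of the wavelength, and this reveals the terms that the singularities of $S(\la)$ miss.

\subsection{Main results}

The first result answers Problem \ref{P1}.

\begin{theorem}\label{main}
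Let $(X_1,g_1)$ and $(X_2,g_2)$ be short-range surfaces with charts $z_1,z_2$. Suppose that $S_1(\la)=S_2(\la)$ for all $\la>0$. Then there is an isometry $\Psi:X_1\to X_2$ such that $z_2\circ\Psi-z_1\in\Sigma^{1-\mu}$.
\end{theorem}

The surfaces may have any topology and may have trapped geodesics. The metrics need not have asymptotic expansions.

\begin{corollary}\label{speed}
A positive sound speed $c\in C^\infty(\R^2)$ with $c-1\in\Sigma^{-\mu}$, $\mu>1$, is determined by its scattering matrix at all energies.
\end{corollary}

The second result answers Problem \ref{P2} in all dimensions.

\begin{theorem}\label{support}
Let $X$ have a conic end \eqref{conic}, and let $R>r_*$. Let $u$ be a smooth solution of the wave equation on $\R\times X$ whose Cauchy data are $O(r^{-\infty})$ on this end. If $\mathcal R_\pm u(s,y)=0$ for all $s<-R$ and $y\in Y$, then the Cauchy data vanish on $\{r>R\}$.
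\end{theorem}

For Cauchy data $(0,f)$ the solution is odd in $t$, so the condition on $\mathcal R_+u$ is enough. We do not treat long-range metrics in either theorem.

\subsection{Plan of the exposition}

Section \ref{basic} collects coordinates near infinity and the known results that we use. Section \ref{uc} proves unique continuation from infinity and Theorem \ref{support}. In Section \ref{low} we show that the low energies determine the metric of a surface up to $O(r^{-\infty})$. Section \ref{bc} removes this error and completes the proof of Theorem \ref{main}. The order of the argument, a support theorem followed by boundary control, is that of \cite{SB05}.

\section{Basic results on short-range surfaces}\label{basic}

\subsection{Coordinates near infinity}

\begin{lemma}\label{iso}
A short-range surface has an admissible chart in which $g=\rho|dz|^2$ with $\rho-1\in\Sigma^{-\mu}$.
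\end{lemma}

\begin{proof}
Write $g=\tilde\rho\,|dz+\beta\,d\bar z|^2$ with $\tilde\rho-1,\beta\in\Sigma^{-\mu}$. Cut off $\beta$ on a large disc, so that its scale-invariant H\"older norm is small. Since $1<\mu<2$, the Cauchy transform $\mathcal C$ maps the weighted H\"older space $C^{0,\alpha}$ with growth $|z|^{-\mu}$ to the space $C^{1,\alpha}$ with growth $|z|^{1-\mu}$. Hence $\varphi=\beta(1+\p\mathcal C\varphi)$ is solved by a Neumann series. The function $\psi=\mathcal C\varphi$ satisfies $\bar\p\psi-\beta\p\psi=\beta$, and Schauder estimates on dyadic annuli give $\psi\in\Sigma^{1-\mu}$. The required chart is $z+\psi$.
\end{proof}

\begin{lemma}\label{normal}
A short-range surface has an admissible chart $re^{i\theta}$, called the normal chart, in which
\[
g=dr^2+\Theta(r,\theta)^2d\theta^2,\qquad \Theta/r-1\in\Sigma^{-\mu}.
\]
It is the same for all admissible starting charts. If two metrics satisfy $g_1-g_2\in\Sigma^{-\kappa}$ in some admissible charts, with $\kappa\ge\mu$, then $|\Theta_1-\Theta_2|\le Cr^{1-\kappa}$.
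\end{lemma}

\begin{proof}
The Christoffel symbols $\Gamma$ belong to $\Sigma^{-1-\mu}$. A curve $\gamma=re^{i\theta}+y(r,\theta)$, with $|y|+r|\p_ry|=O(r^{1-\mu})$, is a geodesic in $r$ if and only if
\begin{equation}\label{geo}
y(r)=-\int_r^\infty(s-r)\,\Gamma(\gamma(s))\big(\p_s\gamma,\p_s\gamma\big)\,ds .
\end{equation}
For large $r$ this is a contraction in the norm $\sup r^{\mu-1}(|y|+r|\p_ry|)$. Differentiating the equation gives $y\in\Sigma^{1-\mu}$. The quantity $g(\p_r\gamma,\p_r\gamma)$ is constant in $r$ and tends to $1$. By the Gauss lemma $g(\p_r\gamma,\p_\theta\gamma)$ is constant in $r$ too. It is $O(r^{1-\mu})$, so it vanishes. This gives the normal chart. The condition on $y$ is preserved by admissible changes, so the chart is unique.

For two metrics, subtract the equations \eqref{geo}, and also their $\theta$-derivatives, and iterate. Each iteration gains a factor $r^{-\mu}$, until $y_1-y_2$, $r\p_r(y_1-y_2)$ and $\p_\theta(y_1-y_2)$ are $O(r^{1-\kappa})$. Since $\Theta=|\p_\theta\gamma|_g$, the last claim follows.
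\end{proof}

In particular, the end of a short-range surface is conic. We often use the following consequence of interpolation. If a function decays faster than every power of $r$ in local $L^2$-norms, and each of its derivatives grows at most polynomially, then it is $O(r^{-\infty})$.

\subsection{Generalized eigenfunctions and waves}

Let $\Delta_0$ be the nonnegative Euclidean Laplacian and $L^{2,s}=\langle z\rangle^{-s}L^2$. A function in $B^*$ is \emph{outgoing} if it has the asymptotics in \eqref{far} with $a_-=0$. We use the following standard results. For (S1) and (S2), see \cite[Ch.~XIV]{Ho} in the plane and \cite{IL,IS} on manifolds. For (S3), see \cite{Ag} and \cite[Section 14.3]{Ho}.

\begin{itemize}
\item[(S1)] On a short-range surface, every solution $e\in B^*$ of $(\Delta-\la^2)e=0$ has the form \eqref{far}. We write $e=P(\la)a_-$. For compactly supported $f\in L^2$, the equation $(\Delta-\la^2)v=f$ has a unique outgoing solution.
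\item[(S2)] The map $\mathcal Ff(\la)=(2\pi)^{-1/2}P(\la)^*f$, $f\in C_c^\infty(X)$, extends to a unitary operator $L^2(X)\to L^2(\R_+;L^2(\mathbb S^1))$, and $\mathcal F\Delta=\la^2\mathcal F$.
\item[(S3)] Let $s>1/2$. The operator $(\Delta_0-\la^2-i0)^{-1}$ is bounded from $L^{2,s}$ to $B^*\subset L^{2,-s}$ and gives the unique outgoing solution. If $u\simeq0$ and $(\Delta_0-\la^2)u\in L^{2,s}$, then $u\in L^{2,s-1}$.
\end{itemize}

\begin{lemma}\label{rapid}
Suppose that $w\simeq0$ and $(\Delta-\la^2)w=O(r^{-\infty})$ on the end of a short-range surface. Then $w=O(r^{-\infty})$.
\end{lemma}

\begin{proof}
Use the chart of Lemma \ref{iso} and cut off $w$ to the end. Then $(\Delta_0-\la^2)w=\la^2(\rho-1)w+O(r^{-\infty})$. We start from $w\in L^{2,-s}$ for all $s>1/2$, and each use of (S3) improves the weight by $\mu-1$. Elliptic estimates control the derivatives.
\end{proof}

We also need Tataru's theorem in the following global form \cite{Tat,KKL,HLOS}. Let $X$ be complete, let $V\subset X$ be open, and put $X(V,s)=\{x:d(x,V)<s\}$.

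\begin{itemize}
\item[(T)] If a solution of the wave equation vanishes on $(-s,s)\times V$, then its Cauchy data at $t=0$ vanish on $X(V,s)$.
\end{itemize}

Finite speed of propagation and (T) give, by duality,
\begin{equation}\label{control}
\overline{\operatorname{span}}\big\{\cos(t\sqrt\Delta)f:\ f\in L^2(V),\ |t|<s\big\}=L^2(X(V,s)).
\end{equation}

\section{Unique continuation from infinity}\label{uc}

In this section $X$ has any dimension $n\ge2$ and has a conic end. Put $\Omega_R=\{(t,r,y):r>|t|+R\}$. Our goal is the following result.

\begin{theorem}\label{ucp}
Let $R>r_*$, and let $u$ be a smooth solution of the wave equation on $\R\times X$. Suppose that $u=O(r^{-\infty})$ uniformly in $\Omega_{R'}$, for each $R'>R$. Then the Cauchy data of $u$ vanish on $\{r>R\}$.
\end{theorem}

Write $g=dr^2+g_r$ and $dV_g=\Theta\,dr\,dy$, where $dy$ is the volume element of $h_0$. By \eqref{conic}, $\p_rg_r\ge(2r^{-1}-Cr^{-2})g_r$. For $b>C$ and large $r$, the right side is at least $2(r+b)^{-1}g_r$. Replacing $r$ by $r+b$ preserves \eqref{conic}, and we make this replacement here and in Section \ref{bc}. Multiplication by $\Theta^{1/2}$ transforms $\Delta$ into
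\begin{equation}\label{L}
L=-\p_r^2+A_r+\frac{(n-1)(n-3)}{4r^2}+q,\qquad \langle A_rv,v\rangle_{L^2(dy)}=\int_Y|d_Yv|^2_{g_r}\,dy ,
\end{equation}
where $q$ and its $y$-derivatives are $O(r^{-3})$. We fix $r_0\ge1$ so large that
\begin{equation}\label{mono}
r^2A_r\text{ is nonincreasing in }r\quad\text{and}\quad |q|\le r_0r^{-3},\qquad\text{for }r\ge r_0 .
\end{equation}

\subsection{A weighted estimate}

The next lemma is a variant of the Carleman estimates of Alexakis and Shao \cite{AS}. The shift of $r$ plays the role of the shifted cones in \cite{ASS}. What matters for us is that the constant does not depend on the potential $c/t^2$.

Let $Q=\{(t,r):r>r_0,\ |t|<r\}$ and $\tau=(r^2-t^2)^{1/2}$.

\begin{lemma}\label{carl}
Let $a\ge1$ and $c\ge0$. Let $v$ be smooth on $\overline Q\times Y$ and vanish near $r=r_0$. Assume that $v$ and $cv/t^2$ are $O(r^{-\infty})$. Then, in $L^2(Q\times Y,\,dt\,dr\,dy)$,
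\begin{equation}\label{carleman}
\|r^{-1}\tau^{a-1}v\|\le\big\|\tau^{a+1}\big(\p_t^2-ct^{-2}+L\big)v\big\| .
\end{equation}
\end{lemma}

\begin{proof}
Put $r=e^s\cosh\phi$ and $t=e^s\sinh\phi$. Then $\tau=e^s$, $dt\,dr=\tau^2ds\,d\phi$, and $\p_r^2-\p_t^2=\tau^{-2}(\p_s^2-\p_\phi^2)$. Let $\psi=\tau^av$ and $F=\tau^{a+2}(\p_t^2-ct^{-2}+L)v$. We have
\begin{equation}\label{conj}
F-\tau^2q\psi=-\psi_{ss}+2a\psi_s-a^2\psi+B(s)\psi,
\end{equation}
where
\[
B(s)=\p_\phi^2+\frac{r^2A_r+(n-1)(n-3)/4}{\cosh^2\phi}-\frac{c}{\sinh^2\phi}.
\]
The operator $B(s)$ is symmetric in $L^2(d\phi\,dy)$, and $B'(s)\le0$ by \eqref{mono}. The derivatives of $\psi$, and the function $c\psi/\sinh^2\phi$, are bounded by $C_N(\cosh\phi)^{-a}r^{-N}$ for every $N$. They are therefore square integrable for $ds\,d\phi=r^{-1}dr\,d\phi$, and we may integrate by parts without boundary terms.

In the rest of the proof we work in $L^2(ds\,d\phi\,dy)$. Pairing \eqref{conj} with $\psi_s$ gives
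\[
\Re\langle F-\tau^2q\psi,\psi_s\rangle=2a\|\psi_s\|^2-\tfrac12\langle B'\psi,\psi\rangle\ge2a\|\psi_s\|^2 .
\]
For fixed $\phi$, the function $\psi$ vanishes where $r\le r_0$. Hence $|\psi|^2\le\log(r/r_0)\int|\psi_s|^2ds$. Since $\int_0^\infty se^{-2s}ds=1/4$, we obtain $\|r_0r^{-1}\psi\|\le\frac12\|\psi_s\|$. As $\tau^2|q|\le r_0/r$, it follows that $(2a-\frac12)\|\psi_s\|\le\|F\|$. Thus $\|r^{-1}\psi\|\le\|F\|$, which is \eqref{carleman}.
\end{proof}

Take $c=0$, $a=N+3/2$ and $v=e^{i\la t}w(r,y)$, and integrate in $t$. This gives the following estimate.

\begin{corollary}\label{helm}
Let $w=O(r^{-\infty})$ be supported in $\{r>r_0\}$. For $N\ge0$ and $\la\in\R$,
\[
\|r^Nw\|_{L^2(dr\,dy)}\le C_N\|r^{N+3}(L-\la^2)w\|_{L^2(dr\,dy)},
\]
where $C_N$ is independent of $\la$.
\end{corollary}

\subsection{Lifting the time variable}

Let $\ell\ge2$ be an integer. We regard a function $w(t)$ as a function of the first coordinate of $\R^{2\ell+1}$ and average it over $O(2\ell+1)$. As a function of the radius, again denoted by $t$, the average is
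\[
M_\ell w(t)=c_\ell\int_{-1}^1w(t\xi)(1-\xi^2)^{\ell-1}d\xi .
\]
The constant is fixed by $M_\ell1=1$, and $c_\ell\le\ell/2$ because $1-\xi^2\ge1-|\xi|$. Averaging commutes with the Laplacian of $\R^{2\ell+1}$, which descends to the weighted Laplacian $\p_t^2+2\ell t^{-1}\p_t$ on the orbit space. This is Darboux's classical identity \cite{John}, and it can be written as
\begin{equation}\label{darboux}
\big(\p_t^2-\ell(\ell-1)t^{-2}\big)\,t^\ell M_\ell w=t^\ell M_\ell(\p_t^2w).
\end{equation}
Moreover, $M_\ell w\to w(0)$ locally uniformly as $\ell\to\infty$.

\begin{proof}[Proof of Theorem \ref{ucp}]
We identify $u$ with $\Theta^{1/2}u$ on the end. Let $R_1=\max(R,r_0)$ and $d=R_1+3$.

\smallskip\noindent\emph{Step 1: the Cauchy data vanish for $r>2d$.}
Let $\chi_0$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $w=\chi_0(r-\langle t\rangle-R_1)u$ and $F=(\p_t^2+L)w$. Both functions are $O(r^{-\infty})$ uniformly in $t\in\R$, and $F$ is supported where $r-|t|\le d$. Since $L$ is independent of $t$, it commutes with $M_\ell$. By \eqref{darboux}, the function $v=t^\ell M_\ell w$ satisfies
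\[
\big(\p_t^2-\ell(\ell-1)t^{-2}+L\big)v=t^\ell M_\ell F .
\]
If $|t|<r$ and $F(t\xi,r,y)\ne0$, then
\[
|t|(1-\xi^2)\le2(|t|-|t\xi|)\le2(r-|t\xi|)\le2d .
\]
Hence $|t^\ell M_\ell F|\le\ell\,r\,(2d)^{\ell-1}\sup_{t'}|F(t',r,y)|$ on $Q\times Y$. Lemma \ref{carl} with $a=1$ gives
\[
\|r^{-1}t^\ell M_\ell w\|_{L^2(Q\times Y)}\le C\ell(2d)^\ell ,
\]
with $C$ independent of $\ell$. Thus $M_\ell w\to0$ in $L^2$ on compact subsets of $\{2d<t<r\}\times Y$. The limit is also $w(0,r,y)$, so $u(0,r,y)=0$ for $r>2d$. The same argument applies to $\p_tu$. By finite speed of propagation, $u=0$ in $\Omega_{2d}$.

\smallskip\noindent\emph{Step 2: vanishing near null infinity.}
By Step 1, $u^+=1_{\{t>0\}}u$ is a smooth solution in $\{r>2d\}$. Fix $R''>R'>R$ and put
\[
v(t,r,y)=\chi_0(r-2d)\,u^+(t-R',r,y).
\]
On $\overline Q\times Y$ this involves only values of $u$ in $\overline{\Omega_{R'}}$, so $v=O(r^{-\infty})$. The function $(\p_t^2+L)v$ is supported where $r\le d':=2d+2$, and there $\tau\le d'$. Lemma \ref{carl} with $c=0$ gives $\|r^{-1}\tau^{a-1}v\|\le C(d')^a$ for all $a\ge1$. Letting $a\to\infty$, we find that $v=0$ where $\tau>d'$. If $0\le t\le r-R''$, then $r^2-(t+R')^2\ge(R''-R')r$. Treating negative times in the same way, we obtain $r_2>R''$ such that
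\[
u(t,r,y)=0\quad\text{for }r\ge r_2,\ |t|\le r-R''.
\]

\noindent\emph{Step 3.} Apply (T) with $V=\{r>r_2\}$ and $s=r_2-R''$. The Cauchy data vanish for $r>R''$, and $R''>R$ was arbitrary.
\end{proof}

\subsection{Radiation fields}

\begin{proof}[Proof of Theorem \ref{support}]
We verify the hypothesis of Theorem \ref{ucp}. By symmetry it is enough to consider $t\ge0$ and $r-t\ge R'>R$.

Let $\Delta_Y$ be the Laplacian of $h_0$, and put $u_k=(1+\Delta_Y)^ku$. By \eqref{conic},
\[
(\p_t^2+\Delta)u_k=r^{-2}B_1\p_ru+r^{-3}B_2u .
\]
Here $B_1,B_2$ are differential operators on $Y$ of orders at most $2k-1$ and $2k+1$, with coefficients bounded uniformly in $r$, and $B_2$ annihilates constants. By elliptic regularity on $Y$, the $L^2(Y)$-norm of the right side is at most $Cr^{-2}\||\nabla u_k|_g\|_{L^2(Y)}$. Apply the energy inequality on $\{t+s<r<s'-t\}$ and let $s'\to\infty$. Since $(t+s)^{-2}$ is integrable in $t$, the energy of $u_k(t)$ in $\{r>t+s\}$ is at most $C$ times its initial energy in $\{r>s\}$. The latter is $O(s^{-N})$ for every $N$. The same holds for the time derivatives of $u_k$.

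Put $U=\Theta^{1/2}\p_tu$. The wave equation and Sobolev's inequality now show that every derivative of $U$ in $(t,r,y)$ is $O((r-t)^{-N})$ for all $N$. We claim that, for every $m\ge0$,
\begin{equation}\label{ind}
|\nabla_Y^kU|\le C_{kmN}\,r^{-m}(r-t)^{-N}\quad\text{for all }k,N .
\end{equation}
We have just seen this for $m=0$. Assume it for some $m$. By \eqref{L}, the function $(\p_t-\p_r)(\p_t+\p_r)U$ satisfies \eqref{ind} with $m+2$ in place of $m$. Integrate along the ray $(t-\xi,r+\xi)$, $0\le\xi\le t$. The term at time zero decays rapidly, and $r-t+2\xi$ increases along the ray. Hence $(\p_t+\p_r)U$ satisfies \eqref{ind} with $m+2$ as well. It follows that $U$ converges in $C^\infty(Y)$ along the ray $(t+\xi,r+\xi)$ as $\xi\to\infty$. The limit is a value of $\mathcal R_+u$ with $s<-R$, so it is zero. Integrating from infinity gives \eqref{ind} for $m+1$.

By interpolation, $U=O(r^{-\infty})$. Integration in $t$ from $0$ gives $u=O(r^{-\infty})$, and Theorem \ref{ucp} applies.
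\end{proof}

\section{From low energies to the asymptotics of the metric}\label{low}

From now on $X_1,X_2$ satisfy the assumptions of Theorem \ref{main}. In this section we prove the following result.

\begin{theorem}\label{asymp}
In the normal charts, $\Theta_1-\Theta_2=O(r^{-\infty})$.
\end{theorem}

We use admissible charts in which $g_j=\rho_j|dz|^2$ for $|z|>R$, with $R\ge2$, and we write $r=|z|$. After increasing $R$, extend $\rho_j$ to a smooth positive function on $\C$ that equals $1$ on the unit disc. Put $\sigma=\rho_1-\rho_2$.

\begin{proposition}\label{gain}
Suppose that $\sigma\in\Sigma^{-\kappa}$ with $\kappa\ge\mu$. After a holomorphic admissible change of the chart of $X_2$, we have $\sigma\in\Sigma^{-\kappa-1/4}$.
\end{proposition}

First, we deduce the theorem from the proposition.

\begin{proof}[Proof of Theorem \ref{asymp}]
Initially $\sigma\in\Sigma^{-\mu}$. By induction, for each $\kappa$ there are admissible charts in which $g_1-g_2\in\Sigma^{-\kappa}$. The functions $\Theta_j$ do not depend on these charts. Lemma \ref{normal} and interpolation give the claim.
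\end{proof}

The proof of Proposition \ref{gain} takes up the rest of the section.

\subsection{The resolvent at low energy}

We omit the index $j$ when only one surface is involved. Let $x=\la z$, and write $\tilde v(x)=v(x/\la)$. On the end, the equation $(\Delta-\la^2)v=0$ becomes
\begin{equation}\label{W}
(\Delta_0-1-W)\tilde v=0,\qquad W=\tilde\rho-1,\qquad |W|\le C\la^\mu|x|^{-\mu}.
\end{equation}
Let $R_0=(\Delta_0-1-i0)^{-1}$. Its kernel is $G(x-x')$, where $G(x)=\frac i4H_0^{(1)}(|x|)$. Since $1<\mu<2$,
\begin{equation}\label{kernel}
\sup_{|x'|\le1}\big\||x|^{-\mu/2}G(x-x')\big\|_{L^2(dx)}<\infty,\qquad
\big\||x|^{-\mu/2}R_0|x|^{-\mu/2}\big\|_{L^2\to L^2}<\infty .
\end{equation}
The first bound follows from the size of $G$ at $0$ and at infinity. The second follows from the first and (S3), by splitting both variables at $|x|=1$.

Let $\chi(|z|)$ be smooth, equal to $0$ for $|z|\le R+1$ and to $1$ for $|z|\ge R+2$. Put $K=X\setminus\{|z|>R+3\}$.

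\begin{lemma}\label{res}
Let $f\in L^2$ be supported in $K$, and let $v$ be the outgoing solution of $(\Delta-\la^2)v=f$. For small $\la$,
\[
\|v\|_{H^2(K)}+\big\||x|^{-\mu/2}\widetilde{\chi v}\big\|_{L^2(dx)}\le C|\log\la|\,\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $N$ be the $L^2$-norm of $v$ on $X\setminus\{|z|>R+4\}$. Elliptic estimates give $\|v\|_{H^2(K)}\le C(N+\|f\|)$. Put
\[
h=(\Delta_0-\la^2\rho)(\chi v)=\rho\chi f+[\Delta_0,\chi]v .
\]
Then $h$ is supported in $|z|\le R+3$ and $\|h\|\le C(N+\|f\|)$. By uniqueness of outgoing solutions, $\widetilde{\chi v}=R_0(\la^{-2}\tilde h+W\widetilde{\chi v})$. The bounds \eqref{W} and \eqref{kernel} imply first that $\||x|^{-\mu/2}\widetilde{\chi v}\|\le C\|h\|$, and then that
\begin{equation}\label{rep}
\chi v(z)=\int G(\la(z-z'))h(z')\,dz'+O(\la^\mu\|h\|),\qquad|z|\le\la^{-1}.
\end{equation}
Integrating the equation satisfied by $(1-\chi)v$ over $X$ gives
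\begin{equation}\label{flux}
\int h\,dz=\int_Xf\,dV+\la^2\int_X(1-\chi)v\,dV .
\end{equation}

It remains to show that $N\le C|\log\la|\,\|f\|$. Otherwise there is a sequence $\la\to0$ along which $N=1$ and $|\log\la|\,\|f\|\to0$. By \eqref{flux}, $\log\la\int h\to0$. Recall that $G(\la z)=-\frac1{2\pi}\log(\la|z|)+\text{const}+o(1)$ locally uniformly in $z$. So by \eqref{rep}, the functions $v$ are bounded in $L^2_{\rm loc}(X)$. Along a subsequence, $h$ converges weakly to some $h_\infty$ with zero integral, and $v$ converges in $L^2_{\rm loc}$ to a nonzero harmonic function $v_\infty$. Moreover,
\[
\chi v_\infty=-\tfrac1{2\pi}\log|\cdot|*h_\infty .
\]
Thus $v_\infty$ tends to zero at infinity, which contradicts the maximum principle.
\end{proof}

\subsection{Waves that avoid the compact part}

For $a>0$, $a\notin\Z$, define
\begin{align*}
\|u\|_a&=\big\||x|^{-a-1}u\big\|_{L^2(|x|<1)}+\big\||x|^{-\mu/2}u\big\|_{L^2(|x|>1)},\\
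\|f\|_a'&=\big\||x|^{-a+1}f\big\|_{L^2(|x|<1)}+\big\||x|^{\mu/2}f\big\|_{L^2(|x|>1)}.
\end{align*}
Let $b_m(x)=J_{|m|}(|x|)e^{im\theta}$, so that $(\Delta_0-1)b_m=0$. These are superpositions of plane waves with densities of equal $L^2$-norm. Hence they are uniformly bounded in $L^{2,-s}$ for each $s>1/2$. Also $|b_m|\le|x|^{|m|}$. Consequently $\|b_m\|_a\le C_a$ for all $|m|>a$.

\begin{lemma}\label{Ga}
There is a linear right inverse $G_a$ of $\Delta_0-1$ such that $\|G_af\|_a\le C_a\|f\|_a'$ and $G_af\in B^*$.
\end{lemma}

\begin{proof}
Since $a>0$, the function $f$ is integrable near $0$. By \eqref{kernel} and (S3), $R_0f\in B^*$ and $\||x|^{-\mu/2}R_0f\|\le C\|f\|'_a$.

In the variable $s=\log|x|$, the operator $|x|^2\Delta_0=-\p_s^2-\p_\theta^2$ has a bounded inverse on $e^{as}L^2(\R\times\mathbb S^1)$. Indeed, $|m^2-(a+i\xi)^2|$ is bounded below for $m\in\Z$ and $\xi\in\R$. The term $|x|^21_{\{|x|<\epsilon\}}$ is a small perturbation if $\epsilon$ is small. We obtain a solution $u^\flat$ of $(\Delta_0-1)u^\flat=f$ in $0<|x|<\epsilon$, depending linearly on $f$, with $\||x|^{-a-1}u^\flat\|\le C\|f\|'_a$. Because $a>0$, the equation also holds across the origin.

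Thus $R_0f-u^\flat$ is a smooth solution $\sum_mc_mb_m$ of the homogeneous equation in $|x|<\epsilon$, with $L^2$-norm at most $C\|f\|_a'$. Its part with $|m|>a$ is $O(|x|^{\lceil a\rceil}\|f\|_a')$ for $|x|<\epsilon/2$. Put $G_af=R_0f-\sum_{|m|<a}c_mb_m$.
\end{proof}

By \eqref{W}, $\|Wu\|_a'\le C\la^\mu\|u\|_a$. So for small $\la$ and $|m|>a$, the equation $\tilde u=b_m+G_a(W\tilde u)$ has a solution. It solves \eqref{W}, belongs to $B^*$, and satisfies
\begin{equation}\label{u}
\|\tilde u\|_a\le C,\qquad\|\tilde u-b_m\|_a\le C\la^\mu .
\end{equation}
In the variable $z$, this gives $\|u\|_{H^2(R<|z|<R+3)}\le C\la^a$ by elliptic estimates. Let $v$ be the outgoing solution of $(\Delta-\la^2)v=(\Delta-\la^2)(\chi u)$ on $X$. The right side is supported in $K$. Therefore $e=\chi u-v\in B^*$ solves $(\Delta-\la^2)e=0$ on all of $X$, and by Lemma \ref{res},
\begin{equation}\label{e}
\|e\|_{H^2(K)}+\big\||x|^{-\mu/2}\widetilde{\chi v}\big\|_{L^2(dx)}\le C\la^a|\log\la| .
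\end{equation}
The constants and the range of $\la$ do not depend on $m$.

\begin{lemma}\label{born}
Suppose that $\sigma\in\Sigma^{-\kappa}$, $\kappa\ge\mu$. There are $C,\la_0>0$ such that
\[
\Big|\int\sigma(x/\la)\,b_m(x)b_{m'}(x)\,dx\Big|\le C\la^{\kappa+1/2},\qquad0<\la\le\la_0,
\]
for all nonzero integers $m,m'$ with $|m|+|m'|\ge\kappa+1$.
\end{lemma}

\begin{proof}
Let $M=\lceil\kappa\rceil+2$, $a=\min(|m|,M)-\frac18$ and $a'=\min(|m'|,M)-\frac18$. Only finitely many pairs $(a,a')$ occur, and
\begin{equation}\label{aa}
a,a'\ge\tfrac78,\qquad a+a'\ge\kappa+\tfrac34 .
\end{equation}
Construct $e_1=\chi u_1-v_1$ on $X_1$ from $(m,a)$, and $e_2=\chi u_2-v_2$ on $X_2$ from $(m',a')$.

Since $S_1(\la)=S_2(\la)$, there is a solution $e_2'\in B^*$ on $X_2$ with $e_1-e_2'\simeq0$. By the equations, also $\nabla(e_1-e_2')\simeq0$ and $\nabla e_2\in B^*$. Consider the Wronskian
\[
\omega(r)=\int_{|z|=r}(e_2\,\p_re_1-e_1\,\p_re_2).
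\]
The Wronskian of $e_2'$ and $e_2$ vanishes, by Green's formula on the compact part of $X_2$. Hence the mean of $\omega$ over $(r,2r)$ tends to zero. Green's formula in the exterior region and \eqref{e} now give
\[
\Big|\int_D\tilde\sigma\,\tilde e_1\tilde e_2\,dx\Big|=|\omega(R+2)|\le C\la^{a+a'}|\log\la|^2,\qquad D=\{|x|>(R+2)\la\}.
\]
On $D$ we have $e_j=u_j-v_j$ and $|\tilde\sigma|\le C\la^\kappa|x|^{-\kappa}$. Since $\mu\le\kappa\le a+a'$, the estimates \eqref{u}, \eqref{e} and the Cauchy--Schwarz inequality give
\begin{align*}
\int_D|\tilde\sigma|\,|\tilde u_1\tilde u_2-b_mb_{m'}|&\le C\la^{\kappa+\mu},\\
\int_D|\tilde\sigma\,\tilde v_1\tilde u_2|&\le C\la^{\kappa+a}|\log\la|\,\big(1+\la^{a'+1+\mu/2-\kappa}\big),\\
\int_D|\tilde\sigma\,\tilde v_1\tilde v_2|&\le C\la^{\mu+a+a'}|\log\la|^2 .
\end{align*}
The term with $\tilde u_1\tilde v_2$ is estimated like the second one. Outside $D$, the integral of $|\tilde\sigma b_mb_{m'}|$ is at most $C\la^{a+a'}$. By \eqref{aa}, all these quantities are $O(\la^{\kappa+1/2})$.
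\end{proof}

\subsection{The Mellin transform}

\begin{proof}[Proof of Proposition \ref{gain}]
Write $\sigma=\sum_k\sigma_k(r)e^{ik\theta}$. The Mellin transforms $\hat\sigma_k(\zeta)=\int_0^\infty\sigma_k(r)r^{\zeta-1}dr$ are holomorphic for $\Re\zeta<\kappa$. On each vertical line there, they decay faster than any power of $|k|+|\zeta|$.

For each $k$, choose $m,m'$ as in Lemma \ref{born} with $m+m'=-k$. Put $p=|m|$, $p'=|m'|$ and $d=|p-p'|$. We make the choice as follows.
\begin{itemize}
\item[(i)] If $|k|\ge\kappa+1$, take $m,m'$ of the same sign, with $d\le1$ and $p+p'=|k|$.
\item[(ii)] If $|k|<\kappa+1$, take $m,m'$ of opposite signs, with $p'=\lceil\kappa\rceil+2$ and $p=p'+|k|$. Then $d=|k|$.
\end{itemize}
By Lemma \ref{born}, the function
\[
I_k(\la)=\la^2\int_0^\infty\sigma_k(r)J_p(\la r)J_{p'}(\la r)\,r\,dr
\]
is $O(\la^{\kappa+1/2})$ for $\la\le\la_0$. For $\la\ge\la_0$ it is $O(\la^\nu)$ for every $\nu\in(1,\kappa]$. Indeed, $|\sigma_k|\le Cr^{-\nu}1_{\{r\ge1\}}$, and $b_m$ is bounded in $L^{2,-\nu/2}$. Both bounds are uniform in $k$. Thus
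\[
\hat I_k(\zeta)=\int_0^\infty I_k(\la)\la^{-\zeta-1}d\la
\]
is holomorphic for $1<\Re\zeta<\kappa+\frac12$, and is bounded on closed substrips uniformly in $k$.

For $1<\Re\zeta<\kappa$, Fubini's theorem gives $\hat I_k=w_k\hat\sigma_k$, where $w_k$ is the Weber--Schafheitlin integral \cite[Section 13.41]{Wat},
\[
w_k(\zeta)=\int_0^\infty t^{1-\zeta}J_p(t)J_{p'}(t)\,dt
=\frac{2^{1-\zeta}\,\Gamma(\zeta-1)\,\Gamma\big(\frac{p+p'+2-\zeta}2\big)}
{\Gamma\big(\frac{\zeta+d}2\big)\,\Gamma\big(\frac{\zeta-d}2\big)\,\Gamma\big(\frac{p+p'+\zeta}2\big)} .
\]
This formula holds for $1<\Re\zeta<p+p'+2$. The zeros of $w_k$ in that range are simple and lie in $\{d,d-2,\dots\}$.

Fix $\kappa_0$ with $\max(1,\kappa-\frac14)<\kappa_0<\kappa$, and let $\Pi=\{\kappa_0\le\Re\zeta\le\kappa+\frac38\}$. This strip contains at most one integer $k_0$, and $k_0\ge2$. In case (i), $w_k$ has no zero in $\Pi$. In case (ii) we have $|k|-2<\kappa-1$, so the only possible zero in $\Pi$ is $\zeta=|k|=k_0$. Since $d$ is bounded, Stirling's formula gives $|w_k(\zeta)|^{-1}\le C(1+|k|+|\zeta|)^C$ on $\Pi$, away from this zero.

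Hence $\hat\sigma_k=\hat I_k/w_k$ extends to $\Pi$ with the same polynomial bound. The only possible pole is a simple one at $\zeta=k_0$, for $k=\pm k_0$, and it can occur only if $k_0\ge\kappa$. Since $\sigma$ is real, there is $\alpha\in\C$ such that
\[
\sigma^\flat=\sigma-2\chi\Re(\alpha z^{-k_0})\in\Sigma^{-\kappa}
\]
has Mellin transforms that are holomorphic and polynomially bounded on $\Pi$. If there is no pole, we take $\sigma^\flat=\sigma$.

On the left edge of $\Pi$ these transforms decay rapidly in $|k|+|\zeta|$. Apply the three lines theorem to $e^{(\zeta-i\eta)^2}\hat\sigma^\flat_k(\zeta)$, for each $\eta\in\R$. It shows that the decay is rapid for $\kappa_0\le\Re\zeta\le\kappa+\frac14$. Mellin inversion on the line $\Re\zeta=\kappa+\frac14$ gives $\sigma^\flat\in\Sigma^{-\kappa-1/4}$.

Finally, if there is a pole, we substitute $z+\frac{\alpha}{1-k_0}z^{1-k_0}$ for $z$ in $g_2$. This change is holomorphic and admissible. It replaces $\rho_2$ by $\rho_2+2\Re(\alpha z^{-k_0})$ modulo $\Sigma^{-k_0-\mu}$. The new difference $\rho_1-\rho_2$ equals $\sigma^\flat$ modulo $\Sigma^{-k_0-\mu}$, and so it belongs to $\Sigma^{-\kappa-1/4}$.
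\end{proof}

\section{From the scattering matrix to the metric structure}\label{bc}

We identify the two ends by their normal charts and shift $r$ by a common constant, as in Section \ref{uc}. Functions on the end of $X_j$ are multiplied by $\Theta_j^{1/2}$. Then both $L^2$-norms are given by $dr\,d\theta$, and $\Delta_j$ becomes an operator $L_j$ of the form \eqref{L}. By Theorem \ref{asymp}, the coefficients of $L_1-L_2$ are $O(r^{-\infty})$. Choose $r_0$ so that \eqref{mono} holds for both operators, and put $r_1=r_0+1$ and $E=\{r>r_1\}$.

By (S2), the operator
\[
T=\mathcal F_2^{-1}\mathcal F_1:L^2(X_1)\to L^2(X_2)
\]
is unitary, and $T\Delta_1=\Delta_2T$. We show that it is induced by an isometry.

\subsection{The operator $T$ on the end}

\begin{lemma}\label{transplant}
Let $f\in C_c^\infty(X_1)$, and put $u_1(t)=\cos(t\sqrt{\Delta_1})f$ and $u_2(t)=\cos(t\sqrt{\Delta_2})Tf$. For every $N\ge0$ there is $C_N$, independent of $f$ and $t$, such that
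\[
\|r^N(u_2(t)-u_1(t))\|_{L^2(E)}\le C_N\|(1+\Delta_1)^2f\|_{L^2(X_1)} .
\]
\end{lemma}

\begin{proof}
Put $a(\la)=\mathcal F_1f(\la)$ and $e_j(\la)=P_j(\la)a(\la)$. On the end, let $w(\la)=e_2(\la)-e_1(\la)$. By (S2), in the sense of distributions on $E$,
\begin{equation}\label{sup}
u_2(t)-u_1(t)=(2\pi)^{-1/2}\int_0^\infty\cos(t\la)\,w(\la)\,d\la .
\end{equation}
Since $S_1(\la)=S_2(\la)$, the functions $e_1(\la)$ and $e_2(\la)$ have the same asymptotics \eqref{far}. Also $(L_2-\la^2)w=(L_1-L_2)e_1=O(r^{-\infty})$. By Lemma \ref{rapid}, $w(\la)=O(r^{-\infty})$ for each $\la$.

We may therefore apply Corollary \ref{helm} to $w$, multiplied by a cutoff which equals $1$ on $E$. Extend $r$ to a smooth positive function on each $X_j$. Elliptic estimates for $e_j$ give
\[
\|r^Nw(\la)\|_{L^2(E)}\le C_N(1+\la^2)\sum_{j=1}^2\|r^{-2}e_j(\la)\|_{L^2(X_j)}
\le C_N(1+\la^2)\,\|a(\la)\|\sum_{j=1}^2m_j(\la),
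\]
where $m_j(\la)$ is the Hilbert--Schmidt norm of $r^{-2}P_j(\la)$. By (S2),
\[
\int_0^\infty\frac{m_j(\la)^2}{(1+\la^2)^2}\,d\la=2\pi\,\|r^{-2}(1+\Delta_j)^{-1}\|_{HS}^2 .
\]
This is finite, because $(1+\Delta_j)^{-1}$ maps $L^2$ to $L^\infty$ on our surfaces and $r^{-2}\in L^2(X_j)$. The Cauchy--Schwarz inequality in $\la$ and \eqref{sup} finish the proof.
\end{proof}

\begin{proposition}\label{identity}
The operator $T$ is the identity on $L^2(E)$, and $g_1=g_2$ on $E$.
\end{proposition}

\begin{proof}
Let $R\ge r_1$, and let $f\in C_c^\infty(X_1)$ have support disjoint from $\{r\ge R\}$. Then $u_1=0$ in $\Omega_R$. As $Tf$ lies in the domain of every power of $\Delta_2$, the wave $u_2$ is smooth, and its derivatives are bounded in $L^2$ uniformly in time. Lemma \ref{transplant} and interpolation give $u_2=O(r^{-\infty})$ in $\Omega_{R'}$ for all $R'>R$. By Theorem \ref{ucp}, $Tf=0$ for $r>R$.

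The same holds for $T^{-1}$. Since $T$ is unitary, it intertwines the multiplications by $1_{\{r>R\}}$ on the two surfaces, for every $R\ge r_1$. Hence $T$ preserves $L^2(E)$ and commutes there with all bounded functions of $r$. In particular it maps $C_c^\infty(E)$ to itself, without enlarging the range of $r$ on the support.

Let $f\in C_c^\infty(E)$, and choose $\varphi\in C_c^\infty(r_1,\infty)$ with $\varphi(r)=r$ near that range. The identity $T[L_1,\varphi]f=[L_2,\varphi]Tf$ reads $T\p_rf=\p_rTf$. Consequently $T$ commutes with the translations $f_s(r,\theta)=f(r-s,\theta)$, $s\ge0$. The function $(T-I)f_s$ is supported in $\{r\ge s\}$. Lemma \ref{transplant} with $t=0$ and $N=1$ gives
\[
\|(T-I)f\|=\|(T-I)f_s\|\le Cs^{-1}\|(1+\Delta_1)^2f_s\| .
\]
The last norm is bounded as $s\to\infty$. Thus $Tf=f$. It follows that $L_1=L_2$ on $E$, and comparing the principal parts gives $\Theta_1=\Theta_2$.
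\end{proof}

\subsection{Boundary control}

The last step is known in substance \cite{BK,HLOS}, and we include a short proof. It combines the slicing by distance functions used in \cite[Section 6]{KLLY} with the algebraic form of the method in \cite{BD}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $y\in E$, and let $V\subset E$ be a small ball centered at $y$. By \eqref{control} and Proposition \ref{identity}, $T$ maps $L^2(X_1(V,s))$ onto $L^2(X_2(V,s))$ for all $s>0$. These sets are the balls centered at $y$. Therefore
\begin{equation}\label{dist}
T\,\varphi(d_1(y,\cdot))\,T^{-1}=\varphi(d_2(y,\cdot)),\qquad y\in E,\quad\varphi\in C_c([0,\infty)),
\end{equation}
as multiplication operators.

The functions $d_j(y,\cdot)$, $y\in E$, separate the points of $X_j$. To see this, suppose that they all agree at $x$ and $x'$. Take a minimizing geodesic to $x$ from a point $y\in E\setminus\{x\}$, and let $y'\in E$ be an interior point of it. Then $d_j(y,x')=d_j(y,y')+d_j(y',x')$. So $x'$ lies on the continuation of the same geodesic, at the same distance from $y$, and $x'=x$.

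By the Stone--Weierstrass theorem, the functions in \eqref{dist} generate $C_0(X_1)$ and $C_0(X_2)$. Thus conjugation by $T$ is an isomorphism of these algebras, and it is induced by a homeomorphism $\Psi:X_1\to X_2$. We have $d_2(y,\Psi(x))=d_1(y,x)$ for $y\in E$, so $\Psi$ is the identity on $E$. Moreover, $TL^2(V)=L^2(\Psi(V))$ for every open set $V\subset X_1$.

For nonempty open sets $V,V'\subset X_j$, formula \eqref{control} gives
\[
d_j(V,V')=\inf\big\{t\ge0:\ \cos(t\sqrt{\Delta_j})L^2(V)\not\perp L^2(V')\big\}.
\]
Hence $d_2(\Psi(V),\Psi(V'))=d_1(V,V')$. Shrinking $V$ and $V'$ to points, we see that $\Psi$ preserves distances. It is therefore a smooth Riemannian isometry, by the Myers--Steenrod theorem. Since it is the identity in the normal charts, which are admissible, $z_2\circ\Psi-z_1\in\Sigma^{1-\mu}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{speed}]
Apply Theorem \ref{main} to $g_j=c_j^{-2}|dz|^2$ on $\C$. The isometry $\Psi$ is a conformal diffeomorphism of $\C$ with $\Psi(z)-z\to0$ at infinity. Hence it is the identity, and $c_1=c_2$.
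\end{proof}

\end{document}
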